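\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\act}{\curvearrowright}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\bpr}{\noindent\textit{Proof}: }
\newcommand{\epr}{~$\blacksquare$\medskip}

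\begin{document}
\title{Mixing actions of $\Z^n\rtimes\SL_2(\Z)$: rigidity of their von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\SL_2(\Z)$ act on $\Z^n$, $n\geq 2$, through its irreducible representation, let $\Gamma$ be any non-amenable subgroup of its image, and set $G=\Z^n\rtimes\Gamma$. We prove that if a free mixing action of $G$ and a free mixing action of an arbitrary countable group have isomorphic II$_1$ factors, then the groups are isomorphic and the actions are conjugate. In particular, the free mixing actions of $\Z^2\rtimes\SL_2(\Z)$ are completely classified by their factors. No deformation of the action is assumed. The main tool is a rigidity theorem for flows on finite von Neumann algebras, proved by rescaling.
\end{abstract}

\section{INTRODUCTION}

Fix $n\geq 2$. By substitution of the variables, $\SL_2(\Z)$ acts on the binary forms of degree $n-1$ with integer coefficients, a lattice that we identify with $\Z^n$. As in Jolissaint and Valette \cite{JV}, we write $G_n$ for the quotient that acts faithfully: it is $\SL_2(\Z)$ or $\PSL_2(\Z)$, according as $n$ is even or odd. These authors showed that the factor $N_n=L(\Z^n\rtimes G_n)$ remembers the parity of $n$, and asked whether it remembers $n$.

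Here we ask what is remembered by the larger factors $L^\infty(X)\rtimes(\Z^n\rtimes G_n)$ attached to actions of the group. Actions on standard probability spaces are always measure preserving, and free means essentially free. Neither constituent of the group suggests rigidity. All free ergodic actions of $\Z^n$ give the same factor \cite{Co}, and so do all non-trivial Bernoulli actions of a given free group \cite{Bow}. For mixing actions of the semidirect product, however, the factor remembers everything.

\begin{Thm}\label{main}
Let $\Gamma$ be a non-amenable subgroup of $G_n$ and set $G=\Z^n\rtimes\Gamma$. Let $G\act X$ be a free action whose restriction to $\Z^n$ is weakly mixing. Let $H\act Y$ be a free mixing action of any countable group. If there is an isomorphism
\[
\pi:L^\infty(Y)\rtimes H\to L^\infty(X)\rtimes G,
\]
then there are isomorphisms $\delta:H\to G$ and $\Phi:Y\to X$ such that $\Phi(hy)=\delta(h)\Phi(y)$. They can be chosen so that, up to an inner automorphism,
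\[
\pi(b\lambda_h)=(b\circ\Phi^{-1})\,a_h\,u_{\delta(h)}\qquad(b\in L^\infty(Y),\ h\in H),
\]
where $\lambda_h,u_g$ are the canonical unitaries and the $a_h$ are unitaries of $L^\infty(X)$.
\end{Thm}

\begin{Cor}\label{cor}
Let $G$ be as above, let $G\act X$ be free and mixing, and set $M=L^\infty(X)\rtimes G$.
\begin{enumerate}
\item[(1)] A free mixing action of $G$ has its factor isomorphic to $M$ if and only if it is conjugate to $G\act X$, up to an automorphism of $G$.
\item[(2)] Among the factors obtained in this way, $M$ determines $n$ and the conjugacy class of $\Gamma$ in $\operatorname{GL}_n(\Z)$.
\item[(3)] The group $\operatorname{Aut}(M)$ is generated by the inner automorphisms, the $\T$-valued cocycles of the action, and the normalizer of $G$ in $\operatorname{Aut}(X)$.
\end{enumerate}
\end{Cor}

For instance, $G$ is a discrete subgroup of $\SL_{n+1}(\R)$, and by the Howe--Moore theorem these results apply to its action on the quotient of $\SL_{n+1}(\R)$ by any lattice. Some hypothesis on the actions is necessary. As observed by Ozawa and Popa \cite{OP}, Fourier transform gives
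\[
L^\infty(\Z_p^n)\rtimes(\Z^n\rtimes\Gamma)\cong L^\infty(\T^n)\rtimes\big((\Z[1/p]/\Z)^n\rtimes\Gamma\big),
\]
where both actions are free and ergodic and the groups are not isomorphic.

The closest earlier results concern special actions. Following Popa's strong rigidity theorem \cite{PoSR}, Ioana \cite{IoB} proved that the Bernoulli actions of a class of groups containing $G$ are W$^*$-superrigid, and Boutonnet \cite{Bou} extended this to mixing Gaussian actions. These proofs use a malleable deformation, which a general mixing action does not have. Theorems that cover all actions of a group, such as those of \cite{HPV,CIK}, rest on a uniqueness property of Cartan subalgebras, which fails for $G$ by the example above. The theorem of Popa and Vaes \cite{PV2} only places a Cartan subalgebra inside the hyperfinite factor $L^\infty(X)\rtimes\Z^n$, up to intertwining. As far as we know, Theorem \ref{main} is the first classification of the factors of all free mixing actions of a non-amenable group with an infinite amenable normal subgroup.

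We point out two limitations. Unlike \cite{IoB,Bou}, we assume that the unknown action is mixing, much as Monod and Shalom \cite{MS} assume mild mixing in their orbit equivalence theorem; we do not know how to remove this assumption. Also, the theorem does not apply to $N_n$ itself.

The proof is based on the following statement. We fix a free ultrafilter $\omega$ on $\mathbb N$, and we write $g^*$ for the inverse transpose of $g\in\Gamma$.

\begin{Thm}\label{flow}
Let $\Gamma<G_n$ be non-amenable. Let $(P,\tau)$ be a tracial von Neumann algebra with separable predual. Suppose given a continuous action $\theta$ of $\R^n$ and an action $\beta$ of $\Gamma$ on $(P,\tau)$, and a homomorphism $U:\Z^n\to\mathcal U(P)$, such that, for $g\in\Gamma$ and $v\in\Z^n$,
\begin{equation}\label{equiv}
\beta_g(U_v)=U_{gv},\qquad\lim_{\xi\to0}\ \sup_{\|x\|\leq1}\|\beta_g\theta_\xi(x)-\theta_{g^*\xi}\beta_g(x)\|_2=0.
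\end{equation}
Let $\mathcal C_P$ be the algebra of elements of $P^\omega$ that are fixed by $\beta$ and commute with $U$. If $p\in P$ is a minimal projection of $\mathcal C_P$, then
\[
\lim_{\xi\to0}\ \sup_{v\in\Z^n}\ \min_{t\in\T}\|\theta_\xi(U_vp)-tU_vp\|_2=0.
\]
\end{Thm}

Relative property (T) gives uniform convergence on $\Z^n$ for deformations that almost commute with $\Gamma$. Theorem \ref{flow} gives it, up to scalars, for deformations that $\Gamma$ only almost normalizes. Every crossed product by $\Z^n$ carries such a deformation, namely the dual action of $\T^n$.

Section 2 collects facts on the representation and on cocycles. Section 3 contains the proof of Theorem \ref{flow}. In Section 4 we apply it to the comultiplication of Popa and Vaes \cite{PV1}, used in the manner of \cite{IoB,IPV}, and we show that the two Cartan subalgebras are conjugate. The proof of Theorem \ref{main} is completed in Section 5.

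\section{ERGODIC PRELIMINARIES}

From now on $V=\Z^n$, the group $\Gamma<G_n$ is non-amenable, and $G=V\rtimes\Gamma$.

\subsection{THE LINEAR REPRESENTATION}

Let $L\subset\PP^1(\R)$ be the limit set of $\Gamma$, acting on lines of linear forms. It is uncountable, and the lines contracted by some hyperbolic element of $\Gamma$ form a dense subset $L_0$ of $L$. If the line $x$ is spanned by $aX+bY$, let $e_x=(aX+bY)^{n-1}\in\R^n$, and let $\zeta_x$ be the linear functional given by evaluation at $(-b,a)$. Both are defined up to a scalar.

\begin{Lem}\label{linear}
\begin{enumerate}
\item[(1)] For any $n$ distinct lines $x$, the $e_x$ form a basis, and so do the $\zeta_x$. If $h$ contracts $x$, then $h^je_x\to0$ and $(h^*)^j\zeta_x\to0$.
\item[(2)] $\Gamma$ preserves no probability measure on $\PP^{n-1}(\R)$. The pair $(G,V)$ has relative property (T), and $\ell^2(V\setminus\{0\})$ has no almost $\Gamma$-invariant vectors.
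\item[(3)] A probability measure on $M_n(\R)$ that is invariant under conjugation by $\Gamma$ is carried by the scalar matrices.
\end{enumerate}
\end{Lem}

\bpr The first claim is Vandermonde's determinant. Let $h$ be hyperbolic, with eigenforms $\ell,\ell'$ and eigenvalues $\mu^{-1},\mu$, where $|\mu|>1$. It acts on $\ell^i\ell'^{\,n-1-i}$ by $\mu^{n-1-2i}$, which gives (1).

By Poincar\'e recurrence, an invariant measure on $\PP^{n-1}(\R)$ is carried by these $n$ eigenlines. Two hyperbolic elements without a common fixed point have no common eigenline, so there is no invariant measure. The dual representation is equivalent to the given one, and relative property (T) follows from Burger's criterion \cite[Proposition 7]{Bu}. Almost invariant vectors in $\ell^2(V\setminus\{0\})$ would yield an invariant measure on $\PP^{n-1}(\R)$.

In (3), recurrence shows that almost every matrix commutes with all hyperbolic elements. It thus has every $e_x$, $x\in L_0$, as an eigenvector, and it is scalar by (1).\epr

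\subsection{UNTWISTING COCYCLES}

The next lemma is a variant of \cite[Theorem 3.1]{PoCS} and \cite[Theorem 3.4]{Fu}.

\begin{Lem}\label{untwist}
Let $\Lambda\act Z$ be weakly mixing, and let $\alpha,\alpha'$ be cocycles with values in a countable group $\Sigma$. Assume that $L^2(Z\times Z\times\Sigma)$ contains a non-zero function $\xi$ which is invariant under the maps
\[
(z,z',s)\mapsto(gz,gz',\alpha(g,z)s\alpha'(g,z')^{-1})\qquad(g\in\Lambda).
\]
Then, for some finite subgroup $\Sigma_0$, the cocycle $\alpha$ is cohomologous to a cocycle into the normalizer of $\Sigma_0$ which, modulo $\Sigma_0$, does not depend on $z$. If $\xi$ is the indicator of the graph of a map $Z\times Z\to\Sigma$, then $\alpha$ is cohomologous to a homomorphism.
\end{Lem}

\bpr View $\xi$ as a map $Z\to L^2(Z\times\Sigma)$. Then $\xi(gz)=\ell(\alpha(g,z))\varrho(g)\xi(z)$, where $\ell$ is left translation and $\varrho$ is a unitary representation commuting with $\ell$. The distance between the $\ell$-orbits of $\xi(z)$ and $\xi(z')$ is invariant, hence constant, and it is zero by separability. The $\ell$-orbits of non-zero vectors are closed and discrete, with finite stabilizers. So $\xi(z)=\ell(f(z))\xi_0$ for some $\xi_0\neq0$ and some measurable $f$. After conjugating $\alpha$ by $f$, we get $\ell(\alpha(g,z))\xi_0=\varrho(g)^{-1}\xi_0$. Take for $\Sigma_0$ the stabilizer of $\xi_0$, which is also that of $\varrho(g)^{-1}\xi_0$. It is trivial in the case of a graph.\epr

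We will also use \cite[Proposition 3.6]{PoCS}: if a cocycle into a countable group is a homomorphism on a normal subgroup that acts in a weakly mixing way, then it is a homomorphism.

\section{RIGIDITY OF FLOWS}

\subsection{RESCALING}

In the setting of Theorem \ref{flow}, put
\[
\psi(\xi,v)=\|p\|_2^{-1}\min_{t\in\T}\|\theta_\xi(U_vp)-tU_vp\|_2 .
\]
This function is even and subadditive in each variable. We assume that the theorem fails. Then there are $0<\eta\leq1/10$ and $\eps_j\to0$ such that, for each $j$, we have $\psi(\xi,v)>\eta$ for some $|\xi|\leq\eps_j$ and some $v\in V$. Let $r_j$ be the least integer for which this happens with $|v|\leq r_j$. Since $\theta$ is continuous, $r_j\to\infty$.

Let $\DD$ be the group of sequences $\xi=(\xi_j)$ in $\R^n$ with $\xi_j=O(\eps_j)$. Let $\VV$ be the group of sequences $v=(v_j)$ in $V$ with $v_j=O(r_j)$. The formulas
\[
\bar\xi=\lim_\omega\xi_j/\eps_j,\qquad\bar v=\lim_\omega v_j/r_j
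\]
define homomorphisms onto $\R^n$, with kernels $\DD_0$ and $\VV_0$. We regard $V$ as the group of constant sequences in $\VV_0$.

Give $Q=pP^\omega p$ its normalized trace. For $\xi\in\DD$, the sequence $(\theta_{\xi_j})$ defines an automorphism $\Theta_\xi$ of $Q$. For $v\in\VV$, we write $U_v$ for the unitary $(U_{v_j}p)$ of $Q$. The hypotheses give:
\begin{enumerate}
\item[(a)] $\beta_g\Theta_\xi=\Theta_{g^*\xi}\beta_g$ and $\beta_g(U_v)=U_{gv}$, and $\Theta_\xi(U_w)=U_w$ for $w\in V$;
\item[(b)] every $\beta$-invariant element of $Q$ that commutes with all $U_w$, $w\in V$, is scalar.
\end{enumerate}
Define
\[
u(\xi,v)=U_v^*\Theta_\xi(U_v),\qquad\Psi(\xi,v)=\min_{t\in\T}\|u(\xi,v)-t\|_2=\lim_\omega\psi(\xi_j,v_j).
\]
Then $\Psi(g^*\xi,gv)=\Psi(\xi,v)$. By the choice of $r_j$, we have $\Psi\leq\eta$ on $\DD_0\times\VV_0$, while $\Psi\geq\eta$ at some point of $\DD\times\VV$. We will reach a contradiction by proving that $\Psi=0$.

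\subsection{A ZERO-ONE LAW}

\begin{Lem}\label{zeroone}
$\Psi$ vanishes on $\DD_0\times\VV_0$.
\end{Lem}

\bpr We first remove the scalars. For $\xi\in\DD_0$, the function $v\mapsto\tau(u(\xi,v))$ is positive definite on $\VV_0$, and its modulus is at least $1-\eta^2/2$. By Wiener's theorem, its spectral measure has an atom $\chi(\xi,\cdot)$ of mass at least $1-\eta^2$. Hence
\[
\|u(\xi,v)-\chi(\xi,v)\|_2\leq2\eta\qquad(v\in\VV_0).
\]
Two characters at uniform distance less than $1$ are equal. Therefore $\chi$ is a bicharacter and $\chi(g^*\xi,gv)=\chi(\xi,v)$.

Let $\hat Q=Q\ot L(\VV_0)$, denote by $l_v$ the canonical unitaries of the second factor, and set $\hat U_v=U_v\otimes l_v$. Extend $\Theta|_{\DD_0}$ and $\beta$ to $\hat Q$ by $\Theta_\xi(l_v)=\overline{\chi(\xi,v)}\,l_v$ and $\beta_g(l_v)=l_{gv}$. Let $Q_0$ be the fixed point algebra of $\DD_0$. It is $\beta$-invariant, it contains $U_w\otimes1$ for $w\in V$, and $\|\hat U_v-E_{Q_0}(\hat U_v)\|_2\leq2\eta$. We have to show that $\hat U_v\in Q_0$.

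Let $e$ be the Jones projection of $Q_0$ and $\Tr$ the trace of $\la\hat Q,e\rg$. Let $T$ be the element of minimal $\|\cdot\|_{2,\Tr}$ in the closed convex hull of $\{\hat U_v^*e\hat U_v:v\in\VV_0\}$. It commutes with the $\hat U_v$, with the right action of $Q_0$, and with $\beta$. Lower semicontinuity of the trace gives
\begin{equation}\label{lsc}
\Tr(a^*Ta)\leq\tau(a^*a)\qquad(a\in\hat Q).
\end{equation}
The vector $T\hat1$ is $\beta$-invariant and lies in the closed convex hull of the elements $\hat U_v^*E_{Q_0}(\hat U_v)$. These belong to the unit ball of $Q\otimes1$, commute with $U_w\otimes1$ for $w\in V$, and have trace at least $1-4\eta^2$. By (b), $T\hat1=t\hat1$ for a scalar $t>1/2$. It follows that $T=t$ on each $\hat U_vL^2(Q_0)$.

Suppose that $z=\hat U_v-E_{Q_0}(\hat U_v)$ is not zero. The spaces $L^2(Q_0)$ and $zL^2(Q_0)$ are orthogonal, and $T=t$ on both. Thus
\[
t\big(e+\|z\|^{-2}zez^*\big)\leq T.
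\]
By (\ref{lsc}), we obtain $t(1+\|z\|^{-2}zz^*)\leq1$. Taking norms gives $2t\leq1$, a contradiction.\epr

\subsection{PROOF OF THEOREM \ref{flow}}

{\bf Step 1: contraction.} For $\zeta,y\in\R^n$, set
\[
\bar\Psi(\zeta,y)=\sup\{\Psi(\xi,v):\bar\xi=\zeta,\ \bar v=y\}.
\]
This function is $\Gamma$-invariant, and it is even and subadditive in each variable. It is also upper semicontinuous. Indeed, suppose that $\Psi(\xi^l,v^l)>c$ for all $l$ and that $(\bar\xi^l,\bar v^l)\to(\zeta,y)$. If $l(j)\to\infty$ slowly enough along $\omega$, the diagonal sequence $(\xi_j^{l(j)},v_j^{l(j)})$ lies over $(\zeta,y)$ and satisfies $\Psi\geq c$.

By Lemma \ref{zeroone}, $\bar\Psi(0,0)=0$. So $\bar\Psi$ vanishes at every point whose $\Gamma$-orbit accumulates at $(0,0)$. By Lemma \ref{linear}(1),
\begin{equation}\label{lines}
\bar\Psi(s\zeta_x,te_x)=0\qquad(s,t\in\R)
\end{equation}
for $x\in L_0$. Taking $s=0$ or $t=0$ and using subadditivity, we get $\bar\Psi(\cdot,0)=\bar\Psi(0,\cdot)=0$. Together with semicontinuity and subadditivity, this shows that $\bar\Psi$ is continuous. Hence (\ref{lines}) holds for all $x\in L$.

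\medskip
{\bf Step 2: bimultiplicativity.} From the definition of $u$,
\begin{equation}\label{coc}
\begin{split}
u(\xi+\xi',v)&=u(\xi,v)\,\Theta_\xi(u(\xi',v)),\\
u(\xi,v+w)&=U_w^*u(\xi,v)U_w\,u(\xi,w).
\end{split}
\end{equation}
Since $\Theta_\xi(U_w)$ commutes with $\Theta_\xi(U_v)$, and $\Theta_{\xi'}$ commutes with $\Theta_\xi$, we also have
\begin{equation}\label{comm}
\begin{split}
\|[U_w,u(\xi,v)]\|_2&\leq2\Psi(\xi,w),\\
\|\Theta_{\xi'}(u(\xi,v))-u(\xi,v)\|_2&\leq2\Psi(\xi',v).
\end{split}
\end{equation}
Let $\mathcal D$ be the von Neumann algebra generated by all $u(\xi,v)$. By (\ref{coc}), (\ref{comm}) and Step 1, the class of $u(\xi,v)$ modulo $\T$ is a continuous function of $(\bar\xi,\bar v)$. Thus $L^2(\mathcal D)$ is separable. For the same reasons, $\Theta$ and $\Ad U$ induce continuous actions of $\R^n$ on $\mathcal D$.

Let $\sigma$ be the maximal spectral type of $\Ad U$ on $L^2(\mathcal D)$. A non-zero vector is orthogonal to $e_x$ for at most $n-1$ lines $x$. So $\sigma(e_x^\perp\setminus\{0\})=0$ for all but countably many $x$. For such $x$, an element of $\mathcal D$ that is fixed by $\R e_x$ is fixed by $\R^n$. The same holds for $\Theta$ and $\R\zeta_x$. Let $L'$ be the set of $x\in L$ having both properties; it is infinite.

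Take $x,x'\in L'$, and suppose that $\bar\xi\in\R\zeta_x$ and $\bar v\in\R e_{x'}$. By (\ref{lines}) and (\ref{comm}), the element $u(\xi,v)$ is fixed by $\R e_x$ under $\Ad U$, and by $\R\zeta_{x'}$ under $\Theta$. It is therefore fixed by both actions. The $\zeta_x$ and the $e_{x'}$ span $\R^n$, so (\ref{coc}) shows that both actions are trivial on $\mathcal D$ and that $u$ is bimultiplicative. Expanding $u(\xi+\xi',v+v')$ in two ways shows that $\mathcal D$ is abelian.

\medskip
{\bf Step 3: conclusion.} Write $\mathcal D=L^\infty(\Omega)$. The element $u(\xi,v)\otimes u(\xi,v)^*$ depends only on $(\bar\xi,\bar v)$, and it is continuous and bimultiplicative. By Stone's theorem, it equals $\exp(i\la\bar\xi,D\bar v\rg)$ for a measurable map $D:\Omega\times\Omega\to M_n(\R)$.

By (a), $D$ is equivariant for the conjugation action of $\Gamma$. Lemma \ref{linear}(3) shows that $D$ is scalar, hence $\Gamma$-invariant. It is also additive along triples, so $D(o,o')=d(o)-d(o')$ for a real function $d$ on $\Omega$. The function that assigns to $o$ the measure of $\{o':d(o')<d(o)\}$ is then a $\beta$-invariant element of $\mathcal D$. It is constant by (b), which forces $d$ to be constant. Hence every $u(\xi,v)$ is scalar, and $\Psi=0$.\epr

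\section{CONJUGACY OF THE CARTAN SUBALGEBRAS}

We keep the hypotheses of Theorem \ref{main} and identify the two factors:
\[
M=A\rtimes G=B\rtimes H,\qquad A=L^\infty(X),\quad B=L^\infty(Y).
\]
Both actions are denoted by $\sigma$. Put
\[
F=\Gamma\cap\{\pm1\},\qquad W=V\rtimes F,\qquad R_0=A\rtimes V,\qquad R=A\rtimes W .
\]
The algebras $R_0$ and $R$ are amenable factors. The group $F$ is trivial for odd $n$.

\subsection{INTERTWINING}

We write $Q\prec N$ for Popa's intertwining relation, and we use the following results.
\begin{enumerate}
\item[(P1)] \cite[I, Section 2]{PoSR} One has $Q\prec N$ if and only if $L^2(\la M,e_N\rg)$ has a non-zero $Q$-central vector, if and only if $L^2(M)$ contains a non-zero $Q$-$N$-bimodule of finite right dimension. Otherwise, any group of unitaries generating $Q$ contains a sequence $w_j$ with $\|E_N(mw_jm')\|_2\to0$ for all $m,m'\in M$.
\item[(P2)] \cite[Theorem A.1]{PoB} If $Q\prec N$ are maximal abelian, then they have non-zero corners that are conjugate by a partial isometry. If they are Cartan subalgebras of a II$_1$ factor, then they are unitarily conjugate.
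\item[(P3)] \cite[I, Theorem 3.1]{PoSR} Since $H\act Y$ is mixing, if $Q$ is diffuse and $Q\prec L(H)$, then $\mathcal N_M(Q)''\prec L(H)$.
\item[(P4)] \cite[Theorem 1.4]{PV2} Since $\Gamma$ is weakly amenable and bi-exact, an amenable subalgebra $Q$ of $M=R_0\rtimes\Gamma$ either satisfies $Q\prec R_0$, or has its normalizer amenable relative to $R_0$.
\end{enumerate}
Mixing of $H\act Y$ also gives
\begin{equation}\label{mix}
\lim_{h\to\infty}\la\lambda_hm\lambda_h^*,m'\rg=0\qquad(m,m'\in M\ominus L(H)).
\end{equation}

\begin{Lem}\label{basic}
\begin{enumerate}
\item[(1)] $L(G)'\cap M^\omega=\C$.
\item[(2)] $L(V)\not\prec B$.
\item[(3)] For every $g\in G$, $\|E_A(\lambda_hu_g^*)\|_2\to0$ as $h\to\infty$ in $H$.
\end{enumerate}
\end{Lem}

\bpr (1) The group $V$ acts ergodically on $X$, and the conjugates under $V$ of an element of $G\setminus V$ are infinite in number. So $L(V)$ is maximal abelian in $M$. By relative property (T), $L(G)'\cap M^\omega\subset L(V)^\omega$, and the last claim of Lemma \ref{linear}(2) finishes the proof.

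(2) By weak mixing, there are $v_j\in V$ such that $\|E_{L(V)}(m^*u_{v_j}m')\|_2\to0$ for all $m,m'\in M\ominus L(G)$. Hence every $L(V)$-subbimodule of $L^2(M)$ of finite right dimension lies in $L^2(L(G))$. If $L(V)\prec B$, then by (P2) some non-zero corner $L(V)q$ is regular in $qMq$. This gives $qMq\subset L(G)$, so $qaq=0$ for all $a\in A$ of trace zero. That is false when $a$ is a unitary of trace zero that is sufficiently almost $V$-invariant, and such unitaries exist since $V$ is amenable.

(3) Let $E=E_{L(H)}$. By (P3), $A\not\prec L(H)$. So, by (P1), there are finite partitions of unity $(p_i)$ in $A$ for which
\[
\sum_i\|E(p_i)\|_2^2=\Big\|\sum_ip_ie_{L(H)}p_i\Big\|_{2,\Tr}^2
\]
is arbitrarily small. With $q_i=u_g^*p_iu_g$, we have
\[
\|E_A(\lambda_hu_g^*)\|_2^2\leq\sum_i\|p_i\lambda_hu_g^*p_i\|_2^2=\sum_i\la\lambda_hq_i\lambda_h^*,p_i\rg .
\]
By (\ref{mix}), the upper limit of the right-hand side is at most $\sum_i\|E(p_i)\|_2\|E(q_i)\|_2$, and this is at most $(\sum_i\|E(p_i)\|_2^2)^{1/2}$.\epr

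\subsection{THE POSITION OF $B$}

We say that the decomposition $M=B\rtimes H$ is \textit{adapted} if $B\subset R$ and there is a surjective homomorphism $\kappa:H\to\Gamma/F$ such that $\lambda_h\in Ru_g$ whenever $\kappa(h)=gF$. In that case $R=B\rtimes K$, where $K=\ker\kappa$. Conjugation by a unitary of $R$ preserves this property.

\begin{Prop}\label{adapted}
The decomposition $M=B\rtimes H$ has a unitary conjugate that is adapted.
\end{Prop}

\bpr {\bf Step 1: we may assume that $B\subset R$.} By (P4), $B\prec R_0$. So there are a $*$-homomorphism $\vartheta:Bp\to qR_0q$ and a non-zero partial isometry $w$ with $w^*w=p\in B$ and $\vartheta(b)w=wb$. Let $B_0$ be a maximal abelian subalgebra of $qR_0q$ containing $\vartheta(Bp)$.

As in \cite[Lemma 1.5]{IoHT}, we may assume that $e=ww^*$ commutes with $B_0$ and that $wBw^*=B_0e$. Indeed, $e$ is an abelian projection of $\vartheta(Bp)'\cap qMq$, so this algebra is finite of type I under the central support of $e$. There, a maximal abelian subalgebra containing $B_0$ contains a non-zero abelian projection. It suffices to compose $w$ with an equivalence between a subprojection of $e$ and this projection.

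The algebra $C=B_0'\cap qMq$ is graded by $\Gamma$, and its component of degree $1$ is $B_0$. Its component of degree $g$ is therefore $B_0c_g$, for a partial isometry $c_g\in R_0u_g$ whose two supports are the same projection of $B_0$. Thus $C$ is a direct integral, over the spectrum of $B_0$, of twisted group algebras of subgroups of $\Gamma$. Since $eCe=B_0e$, these algebras have minimal projections on the support of $e$, so the subgroups are finite there. Cutting by a projection of $B_0$, we may assume that they all equal one finite group $\Lambda$, and that $b\mapsto be$ is injective on $B_0$.

The factor $eMe$ is generated by elements $x$ that implement partial automorphisms of $B_0$. Each homogeneous component $x_g\in R_0u_g$ of such an $x$ implements the same partial automorphism. If $x_g\neq0$ and $l\in\Lambda$, then $x_gc_lx_g^*$ is a non-zero element of $C$ of degree $glg^{-1}$. So $g$ normalizes $\Lambda$. As $eMe$ is not amenable, the normalizer of $\Lambda$ is infinite, which forces $\Lambda\subset F$. Hence $wBw^*\subset C\subset R$. Shrink $p$ so that $1/\tau(p)$ is an integer. Since $B$ is Cartan and $R$ is a factor, $w$ then extends to a unitary that conjugates $B$ into $R$.

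\medskip
{\bf Step 2: a cocycle.} Put $\bar\Gamma=\Gamma/F<\PSL_2(\Z)$. The spaces $Ru_g$ grade $M$ by $\bar\Gamma$. Since $B\subset R$ is maximal abelian in $M$, the homogeneous components of $\lambda_h$ have the form $\lambda_hb_\gamma$ with $b_\gamma\in B$. For $\gamma\neq\gamma'$, the element $b_\gamma^*b_{\gamma'}$ of $B$ has non-trivial degree, so it vanishes. Thus the $b_\gamma$ form a partition of unity, and they define a cocycle $c:H\times Y\to\bar\Gamma$.

The kernel of $c$ is an equivalence relation $\mathcal N$ whose von Neumann algebra is $R$. So $\mathcal N$ is ergodic and amenable. Every degree occurs. By ergodicity of $\mathcal N$, any measurable map $Y\to\bar\Gamma$ is therefore the degree of some element of the full group of $H\act Y$.

\medskip
{\bf Step 3: $c$ is cohomologous to a homomorphism.} Let $\mathcal N_1$ be the relation on $Y\times Y$ that joins $(y,y')$ to $(hy,hy')$ when $c(h,y)=1$. It is amenable, and it is normal in the orbit relation of the diagonal action.

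It is also ergodic. An invariant function is a map $\xi:Y\to L^2(Y)$ with $\xi(hy)=\sigma_h\xi(y)$ along $\mathcal N$. By recurrence, $\xi(y)$ is a limit of vectors $\sigma_h\xi(y)$ with $h\to\infty$. By mixing, $\xi(y)$ is then a constant function, and we conclude by ergodicity of $\mathcal N$.

We apply Adams' argument \cite{Ad} to the cocycle $c_2(h,y,y')=c(h,y')$. There is no map $Y\times Y\to\Prob(\PP^1(\R))$ that is $c_2$-equivariant for all of $H$. Indeed, its integral over $y$ would be $\mathcal N$-invariant, hence constant, hence a $\bar\Gamma$-invariant measure. On the other hand, maps that are equivariant along $\mathcal N_1$ exist, by amenability. If all of them had supports with at most two points, then by convexity there would be a largest support. By normality it would be $H$-equivariant, which was just excluded.

So one of these maps has supports with at least three points. The group $\bar\Gamma$ acts properly on triples of distinct points, so we get an $\mathcal N_1$-equivariant map into the finite subsets of $\bar\Gamma$, and then one into the hyperbolic plane. The latter is not unique: otherwise it would be $H$-equivariant, and visual measures would give the same contradiction. Two such maps give an equivariant map into the unit tangent bundle $\PSL_2(\R)$, and thus an $\mathcal N_1$-equivariant map $f:Y\times Y\to\bar\Gamma$.

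The cocycle $f(hy,hy')^{-1}c(h,y')f(y,y')$ is trivial on the normal ergodic subrelation $\mathcal N_1$. So it equals $\kappa_0(c(h,y))$ for an endomorphism $\kappa_0$ of $\bar\Gamma$. By Lemma \ref{untwist}, $c(h,y)=f_1(hy)\kappa(h)f_1(y)^{-1}$ for a homomorphism $\kappa$. Finally, conjugate by an element of the full group of degree $f_1^{-1}$. This preserves $B$ and makes each $\lambda_h$ homogeneous of degree $\kappa(h)$. The map $\kappa$ is onto because every degree occurs.\epr

\subsection{THE COMULTIPLICATION}

From now on the decomposition is adapted. Define $\Delta:M\to M\ot M$ by $\Delta(b\lambda_h)=b\lambda_h\otimes\lambda_h$. Then $\Delta(R)\subset R\ot R$, and for $g\in\Gamma$ the unitary
\[
x_g=\Delta(u_g)(u_g\otimes u_g)^*
\]
belongs to $R\ot R$. For $v\in V$, write $u_v=\sum_{k\in K}b_k(v)\lambda_k$ and set $\rho_v(k)=\|b_k(v)\|_2^2$. This is a probability measure on $K$. By Lemma \ref{basic}(2), there is a sequence $(v_j)$ in $V$ with
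\begin{equation}\label{escape}
\rho_{v_j}(k)\to0\qquad(k\in K).
\end{equation}

The next proof uses the map $V\setminus\{0\}\to\PP^{n-1}(\R)$ in the way of \cite{Bu,Oz,Jo}.

\begin{Prop}\label{sep}
The algebra $\mathcal C=\Delta(L(G))'\cap(R\ot R)^\omega$ is $\|\cdot\|_2$-separable.
\end{Prop}

\bpr {\bf Step 1: $\mathcal C\subset(R\ot L(K))^\omega$.} Let $z=x\otimes m$ and $z'=x'\otimes m'$ be contractions, with $x\in B\lambda_s$, $x'\in B\lambda_{s'}$ and $m,m'\in R\ominus L(K)$. Expanding $\Delta(u_v)$, we find
\[
|\la\Delta(u_v)z,z'\Delta(u_v)\rg|\leq\sum_{k\in K}\rho_v(k)^{1/2}\rho_v(s'^{-1}ks)^{1/2}\,|\la\lambda_km\lambda_s^*\lambda_k^*,m'\lambda_{s'}^*\rg| .
\]
By (\ref{mix}) and (\ref{escape}), this tends to $0$ along $(v_j)$. Hence the commutant of $\Delta(L(V))$ in $R\ot R$ lies in $R\ot L(K)$. Relative property (T) now gives the claim.

\medskip
{\bf Step 2: a boundary map for $K$.} For $\varphi\in C(\PP^{n-1}(\R))$, let $D_\varphi$ be the operator on $L^2(R)$ that multiplies $Au_{(v,\eps)}$ by $\varphi([v])$ if $v\neq0$, and by $0$ if $v=0$. Set $\hat\varphi(k)=\la D_\varphi\lambda_k,\lambda_k\rg$ for $k\in K$. By Lemma \ref{basic}(3), each Fourier coefficient of $\lambda_k$ over $A$ tends to $0$ as $k\to\infty$. In particular $\hat1(k)\to1$. We claim that, if $\kappa(h)=gF$, then
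\begin{equation}\label{bdry}
\lim_{k\to\infty}\big(\hat\varphi(hkh^{-1})-\widehat{\varphi\circ g}(k)\big)=0 .
\end{equation}
Write $\lambda_h=xu_g$ with $x\in\mathcal U(R)$. Conjugation by $u_g$ exchanges $D_\varphi$ and $D_{\varphi\circ g}$. Left and right multiplication by $au_t$, for $a\in A$ and $t\in W$, commute asymptotically with $D_\varphi$ on bounded sequences whose Fourier coefficients tend to $0$. Approximating $x$ in $\|\cdot\|_2$ by contractions that are finite sums of such elements, we obtain (\ref{bdry}).

\medskip
{\bf Step 3: tightness.} We have
\[
L^2(M\ot L(H))=\bigoplus_{k\in H}(1\otimes\lambda_k)L^2(\Delta(M)).
\]
Right multiplication by $\Delta(M)$ preserves each summand. Left multiplication by $\Delta(b\lambda_h)$ sends the summand $k$ to the summand $hkh^{-1}$. We let $\hat\varphi$, extended by $0$ outside $K$, act diagonally on this sum, and hence on the ultrapower of this Hilbert space. Consider the $\Delta(M)$-bimodule
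\[
\mathcal H=\bigoplus_{k\in K}(1\otimes\lambda_k)L^2(\Delta(M)^\omega).
\]
Let $y\in\mathcal C$, and let $y'$ be its component orthogonal to $\mathcal H$. Then $y'$ commutes with $\Delta(L(G))$, and $\|\Delta(m)y'\|_2\leq\|m\|_2\|y\|$ for $m\in M$. By Step 1, $y'$ is represented by vectors supported on summands $k\in K$ with $k\to\infty$. So $\nu(\varphi)=\la\hat\varphi y',y'\rg$ defines a measure on $\PP^{n-1}(\R)$ of mass $\|y'\|_2^2$.

Let $g\in\Gamma$. If $m$ is a finite sum of elements $b\lambda_h$ with $\kappa(h)=gF$, then (\ref{bdry}) gives $\hat\varphi\,\Delta(m)y'=\Delta(m)\,\widehat{\varphi\circ g}\,y'$. Pair this identity with $\Delta(u_g)y'=y'\Delta(u_g)$, and let contractions $m$ of this form tend to $u_g$ in $\|\cdot\|_2$. We obtain $\nu(\varphi)=\nu(\varphi\circ g)$. By Lemma \ref{linear}(2), $\nu=0$. Thus $\mathcal C\subset\mathcal H$.

\medskip
{\bf Step 4.} Let $E$ be the expectation onto $\Delta(M)^\omega$. For $y,y'\in\mathcal C$, the element $E(y^*y')$ is scalar by Lemma \ref{basic}(1). An orthonormal family $(y_i)$ in $\mathcal C$ is therefore orthonormal over $\Delta(M)^\omega$, and Bessel's inequality gives
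\[
\sum_i\|E((1\otimes\lambda_k^*)y_i)\|_2^2\leq1\qquad(k\in K).
\]
So the countably many coordinate maps of the isometry $L^2(\mathcal C)\to\mathcal H$ are Hilbert--Schmidt, and $L^2(\mathcal C)$ is separable.\epr

We now apply Theorem \ref{flow}. The result is a lower bound on heights, in the sense of \cite{IoB,IPV}.

\begin{Prop}\label{height}
There is $c>0$ such that, for every $v\in V$, some $g\in W$ satisfies
\[
\sum_{k\in K}\rho_v(k)\,\|E_A(\lambda_ku_g^*)\|_2^2\geq c .
\]
\end{Prop}

\bpr Let $\theta_\xi(au_v)=e^{i\la\xi,v\rg}au_v$ be the dual action on $R_0$, and let $\alpha_g=\Ad u_g$. Then $\alpha_g\theta_\xi=\theta_{g^*\xi}\alpha_g$ on $R_0$. If $F$ is trivial, set $S=R_0=R$. Otherwise set $S=M_2(R_0)$, let $\theta$ and $\alpha$ act entrywise, and embed $R$ in $S$ by
\[
x+x'u_{-1}\mapsto\begin{pmatrix}x&x'\\ \alpha_{-1}(x')&\alpha_{-1}(x)\end{pmatrix}\qquad(x,x'\in R_0).
\]
This embedding is $\alpha$-equivariant. Its image is the fixed point algebra of an involution of $S$ that commutes with $\alpha$.

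On $P=R\ot S$, consider the flow $\id\otimes\theta$, still written $\theta$, the unitaries $U_v=\Delta(u_v)$, and the automorphisms $\beta_g=\Ad x_g\circ(\alpha_g\otimes\alpha_g)$. Since $g\mapsto x_g$ is a cocycle, $\beta$ is an action. It extends $\Ad\Delta(u_g)$. Condition (\ref{equiv}) holds because $\|\theta_\xi(x_g)-x_g\|_2\to0$ as $\xi\to0$.

The algebra $\mathcal C$ is the fixed point algebra of an automorphism of $\mathcal C_P$ of order at most two. So $\mathcal C_P$ is separable, by Proposition \ref{sep}. It follows that every bounded, weakly null sequence in $P$ that is asymptotically fixed by $\beta$ and $\Ad U$ tends to $0$ in $\|\cdot\|_2$. Otherwise it would have an asymptotically orthogonal subsequence bounded away from $0$, whose reparametrizations would give uncountably many orthogonal elements of $\mathcal C_P$. Hence $\mathcal C_P\subset P$, and $\mathcal C_P$ has no diffuse corner. Let $p$ be one of its minimal projections.

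For $z\in P$ and $q\in V$, let $z_q$ be the $q$-th spectral component of $z$ for the periodic flow $\theta$. Let $m_v$ be the probability measure $q\mapsto\|(U_vp)_q\|_2^2/\|p\|_2^2$. By Theorem \ref{flow}, its Fourier transform has modulus at least $1/2$ on a neighbourhood of $0$ that does not depend on $v$. Plancherel's formula gives
\[
\max_qm_v(q)\geq\sum_qm_v(q)^2\geq c_1>0 .
\]
Choose a finite sum $p'$ of spectral components of $p$ with $\|p-p'\|_2\leq\frac12\sqrt{c_1}\,\|p\|_2$. Since $(U_vp')_q$ is a sum of a fixed number of terms $(U_v)_{q-w}\,p_w$, we get $\max_q\|(U_v)_q\|_2\geq c_2>0$ for all $v$. Finally, $\|(U_v)_q\|_2^2$ is at most the sum, over the elements $g=(\pm q,\eps)$ of $W$, of
\[
\|E_{M\ot A}(\Delta(u_v)(1\otimes u_g^*))\|_2^2=\sum_k\rho_v(k)\|E_A(\lambda_ku_g^*)\|_2^2 .
\]
There are at most four such $g$.\epr

\subsection{MIXING AND ABELIAN SUBALGEBRAS}

The following lemma plays the role of the clustering arguments of \cite{IoB,Bou}. It rests on the incompatibility of mixing with recurrence, an idea that goes back to \cite{FW}.

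\begin{Lem}\label{wander}
Let $(h_j)$ be a sequence of distinct elements of $K$. Assume that $h_j^{-1}sh_j$ is eventually constant for every $s$ in a finite index subgroup $K_0$ of $K$. If $A\not\prec B$ inside $R$, then
\[
\|E_A(m\,\sigma_{h_j}(b))\|_2\to0
\]
for all $m\in R$ and all $b\in B$ of trace zero.
\end{Lem}

\bpr Let $\iota(s)$ be the eventual value of $h_j^{-1}sh_j$; the map $\iota:K_0\to K$ is injective. Assume that $\|m\|,\|b\|\leq1$. Suppose, after passing to a subsequence, that the elements $a_j=E_A(m\sigma_{h_j}(b))$ satisfy $\|a_j\|_2\geq c>0$.

On $L^2(R)$, the algebra $\mathcal A=B\vee JAJ$ is abelian and normalized by $\lambda_K$. Let $T\in\mathcal A$ be a weak limit point of
\[
T_N=\frac1N\sum_{j\leq N}\sigma_{h_j}(b)\,Ja_jJ .
\]
Since $\la T_N\hat1,\widehat{m^*}\rg=\frac1N\sum_{j\leq N}\|a_j\|_2^2\geq c^2$, we have $T\neq0$.

For a finite set $E\subset K_0$, put $b_E=\sum_{s\in E}\sigma_{\iota(s)}(b)$. The Cauchy--Schwarz inequality in $\mathcal A$ gives
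\[
\Big|\sum_{s\in E}\lambda_sT_N\lambda_s^*\Big|\leq\Big(\frac1N\sum_{j\leq N}\sigma_{h_j}(|b_E|^2)\Big)^{1/2}+O(1/N).
\]
By mixing, the right-hand side converges strongly to the constant $\|b_E\|_2$. Hence
\begin{equation}\label{bessel}
\Big\|\sum_{s\in E}\lambda_sT\lambda_s^*\Big\|\leq\|b_E\|_2 .
\end{equation}

View $\mathcal A$ as an algebra of functions on a measure space. After multiplying $T$ by a scalar of modulus one, we may assume that $\{\operatorname{Re}T>\eps\}$ is not null for some $\eps>0$. By mixing, every infinite subset of $K_0$ contains sets $E$ of any cardinality $r$ with $\|b_E\|_2^2\leq r+1$. So (\ref{bessel}) shows that almost every point lies in only finitely many $K_0$-translates of $\{\operatorname{Re}T>\eps\}$. The number of these translates is a $K_0$-invariant function. Restricting to a set where it is bounded, we get a non-zero projection $f\in\mathcal A$ with $\sum_{s\in K_0}\lambda_s^*f\lambda_s\leq C$ for some constant $C$.

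The range of $f$ is a $B$-$A$-bimodule. Its left dimension is
\[
\sum_{k\in K}\la f\hat\lambda_k,\hat\lambda_k\rg\leq C\,[K:K_0].
\]
By (P1), $A\prec B$ inside $R$, a contradiction.\epr

\begin{Prop}\label{cartan}
The algebras $A$ and $B$ are conjugate by a unitary of $R$.
\end{Prop}

\bpr By Proposition \ref{height} and (\ref{escape}), there are $c>0$, distinct elements $h_j\in K$, and elements $g_j\in W$, such that $a_j=E_A(\lambda_{h_j}u_{g_j}^*)$ satisfies $\|a_j\|_2^2\geq c$.

We first check the hypothesis of Lemma \ref{wander}. Let $K_0$ be the group of those $s\in K$ for which $h_j^{-1}sh_j$ is constant on a set belonging to $\omega$. In $R^\omega$, consider the subalgebra $\mathcal B=A^\omega\rtimes W$ and the unitaries $\lambda=(\lambda_{h_j})$ and $u=(u_{q_j})$, where $q_j\in V$ is the translation part of $g_j$. Let $f$ be the projection onto the closure of $uL^2(\mathcal B)+u^*L^2(\mathcal B)$. It commutes with $R$, its trace in $\la R^\omega,e_{\mathcal B}\rg$ is at most $2$, and $\|f\hat\lambda\|_2^2\geq c$. By Lemma \ref{basic}(3), the modules $\lambda_s\lambda L^2(\mathcal B)$, for $s\in K/K_0$, are pairwise orthogonal. Therefore $c\,[K:K_0]\leq\Tr(f)\leq2$. Passing to a subsequence, we may assume that $h_j^{-1}sh_j$ is eventually constant for all $s\in K_0$.

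Suppose that $A\not\prec B$ inside $R$. Let $e_1,\ldots,e_N$ be a partition of unity in $B$ into projections of trace $1/N$. Put $z_j=\lambda_{h_j}u_{g_j}^*$ and $e_{ij}=u_{g_j}e_iu_{g_j}^*$, so that $\sigma_{h_j}(e_i)=z_je_{ij}z_j^*$. Then
\[
\sum_i\tau\big(\sigma_{h_j}(e_i)\,a_je_{ij}a_j^*\big)=\sum_i\|e_{ij}z_j^*a_je_{ij}\|_2^2\geq|\tau(z_j^*a_j)|^2\geq c^2 .
\]
Since $e_{ij}\leq2E_{R_0}(e_{ij})$, the elements $m_{ij}=a_jE_{R_0}(e_{ij})a_j^*$ satisfy
\begin{equation}\label{lower}
\sum_i\tau(\sigma_{h_j}(e_i)\,m_{ij})\geq c^2/2 .
\end{equation}
Conjugation by $g_j$ acts on $V$ as $\pm1$. So, up to that sign, the Fourier coefficients of $m_{ij}$ over $A$ are dominated in $\|\cdot\|_2$ by those of $E_{R_0}(e_i)$, uniformly in $j$. By Lemma \ref{wander}, each Fourier coefficient of $\sigma_{h_j}(e_i-1/N)$ tends to $0$. Hence the upper limit of the left-hand side of (\ref{lower}) is at most
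\[
\limsup_j\frac1N\sum_i\tau(m_{ij})\leq\frac1N .
\]
This is absurd for large $N$. So $A\prec B$ inside the factor $R$, and (P2) applies.\epr

\section{PROOF OF THEOREM \ref{main}}

By Propositions \ref{adapted} and \ref{cartan}, we may assume that the decomposition is adapted and that $A=B$. So $G$ and $H$ act on the same space $X$, with the same orbits. Let $c:G\times X\to H$ and $c':H\times X\to G$ be the orbit cocycles. Let $G$ act on $Z=X\times X$ by $g(x,y)=(gx,c(g,x)y)$, and consider the cocycle
\[
e:G\times Z\to G,\qquad e(g,x,y)=c'(c(g,x),y).
\]
It maps $V\times Z$ into $W$, and $v\mapsto e(v,z)$ is injective for almost every $z$.

The group $V$ acts on $Z$ in a weakly mixing way. Indeed, an invariant function on $Z\times Z$ is a map $\xi:X\times X\to L^2(X\times X)$ with
\[
\xi(vx,vx')=(\sigma_{c(v,x)}\otimes\sigma_{c(v,x')})\,\xi(x,x').
\]
As $v\to\infty$, both $c(v,x)$ and $c(v,x')$ tend to infinity. Recurrence and mixing of $H$ show that $\xi$ has scalar values. It is then constant, by weak mixing of $V\act X$.

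Proposition \ref{height} now says that, for every $v\in V$, the function $e(v,\cdot)$ takes some value on a set of measure at least $c_0$, where $c_0>0$ is independent of $v$. So $e(v,z)=e(v,z')$ on a subset of $Z\times Z$ of measure at least $c_0^2$. In the representation of Lemma \ref{untwist}, with $\Sigma=W$ and $\alpha=\alpha'=e|_V$, the indicator of $Z\times Z\times\{1\}$ thus has all its coefficients at least $c_0^2$. Hence there is a non-zero invariant vector, and the lemma applies.

A non-trivial finite subgroup of $W$ is its own normalizer. If $e|_V$ were cohomologous to a cocycle into a finite group, recurrence would contradict the injectivity of $e(\cdot,z)$. So $e|_V$ is cohomologous to a homomorphism. By the normality result recalled after Lemma \ref{untwist}, $e$ is cohomologous to a homomorphism $\delta_0:G\to G$. Taking $g=c'(h,x)$, this gives a map $f:X\times X\to G$ with
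\[
f(hx,hy)=c'(h,y)\,f(x,y)\,\delta_0(c'(h,x))^{-1}\qquad(h\in H).
\]
By the last part of Lemma \ref{untwist}, $c'(h,y)=f_1(hy)^{-1}\delta(h)f_1(y)$ for a homomorphism $\delta:H\to G$ and a measurable map $f_1:X\to G$.

Set $\Phi(y)=f_1(y)y$, so that $\Phi(hy)=\delta(h)\Phi(y)$. The map $\Phi$ is piecewise given by elements of $G$. Hence the function $N(x)=\#\Phi^{-1}(x)$ has integral $1$, and it is $\delta(H)$-invariant. Let $X_0=\{N>0\}$. If $\Phi(y')=g\Phi(y)$, then $y'\in Hy$, and freeness gives $g\in\delta(H)$. So the sets $gX_0$, for $g\in G/\delta(H)$, form a finite partition of $X$ that is permuted by $G$. By weak mixing, $\delta$ is onto. Then $N$ is $G$-invariant, so $N=1$ and $\Phi$ is an isomorphism. By freeness, $\delta$ is injective.

Finally, $\Phi$ belongs to the full group, so it is implemented by a unitary $w\in M$ that normalizes $A$. The unitaries $w\lambda_hw^*$ and $u_{\delta(h)}$ induce the same automorphism of $A$. They therefore differ by a unitary $a_h\in A$.\epr

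{\emph{Proof of Corollary \ref{cor}:}} The restriction to $V$ of a mixing action of $G$ is mixing, so Theorem \ref{main} applies and gives (1) and (3). An abelian normal subgroup of $G$ has its image in $\Gamma$ contained in $F$. If it contained an element $(v,-1)$, it would contain $2V$, with which that element does not commute. So $V$ is the largest abelian normal subgroup of $G$. The isomorphism class of $G$ therefore determines $V$ and the image of $G$ in $\operatorname{Aut}(V)$, which proves (2).\epr

\end{document}
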